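\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator*{\colim}{colim}

\title{Stein manifolds with prescribed growth of symplectic homology}
\author{Claude}
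\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We will show that for all large $n$, every non-decreasing computable function of at most exponential growth is the growth function of the rational symplectic homology of a finite type Stein structure on $\R^{2n}$.
So in one fixed dimension every computable real number $\alpha\geq 0$ is a growth rate, and growth strictly between polynomial and exponential occurs.
The same is true with $\R^{2n}$ replaced by any finite type Stein manifold of that dimension with vanishing first Chern class.
The proof encodes a universal Turing machine in a wrapped Fukaya category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the inverse problem for the growth of symplectic homology.
We ask which growth functions occur, and we answer this for computable functions in high dimensions.
All Floer groups have rational coefficients.

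Let $X$ be a finite type Stein manifold with a trivialization of its canonical bundle.
Its symplectic homology is filtered by action, and we define
\[ a_X(\lambda):=\operatorname{rank}\big(SH_*^{\leq\lambda}(X)\to SH_*(X)\big).\]
We write $f\asymp g$ if there is a constant $c$ such that $f(\lambda)\leq c\,g(c\lambda)$ and $g(\lambda)\leq c\,f(c\lambda)$ for all large $\lambda$.
Up to this relation $a_X$ is a symplectic invariant (\cite[Section 4]{Sei}, \cite[Section 4]{McL1}).
Hence so is the {\it growth rate}
\[\Gamma(X):=\varlimsup_{\lambda\to\infty}\frac{\log a_X(\lambda)}{\log\lambda}.\]

McLean \cite{McL1} proved that $\Gamma(X)\leq\dim_{\mathbb C}X$ for smooth affine varieties, whereas $\Gamma=\infty$ for many cotangent bundles.
A parallel theory for wrapped Floer cohomology is in \cite{McL3}.
In general $a_X$ is non-decreasing and at most exponential (see \cite{FLS} for a bound by topological entropy).
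One would like to know if anything more is true.
Are finite growth rates integers? Are they bounded in terms of the dimension? Is there a gap between polynomial and exponential growth?
Our main theorem says that none of these things is true.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property.
Let $n\geq n_0$, and let $f:\N\to\N_{>0}$ be a non-decreasing computable function which is bounded above by an exponential function.
Then there is a finite type Stein manifold $X$ diffeomorphic to $\R^{2n}$ with $a_X\asymp f$.
\end{theorem}

This is a special case of a more general statement.
A set $S$ of words in the letters $0,1$ is {\it co-enumerable} if some algorithm lists the words that are not in $S$.
We write $|w|$ for the length of a word $w$, and $S(\lambda)$ for the number of words in $S$ of length at most $\lambda$.

\begin{theorem}\label{thm:general}
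Let $V$ be a connected finite type Stein manifold of complex dimension $n\geq n_0$ with a trivialization of its canonical bundle, and let $S$ be a co-enumerable set.
Then the smooth manifold $V$ has a finite type Stein structure $X$, homotopic to the given one as an almost complex structure, with
\[a_X(\lambda)\asymp 1+S(\lambda).\]
\end{theorem}

Both theorems are proven in Section \ref{section:proofs}, along with the following corollaries.

\begin{corollary}\label{cor:rates}
For $n\geq n_0$, every computable real number $\alpha\geq 0$ is the growth rate of a finite type Stein structure on $\R^{2n}$.
In particular the growth rates in this dimension are dense in $[0,\infty)$.
\end{corollary}

\begin{corollary}\label{cor:intermediate}
For $n\geq n_0$ and every rational number $0<\beta<1$, there is a finite type Stein structure $X$ on $\R^{2n}$ with $a_X(\lambda)\asymp\exp(\lambda^\beta)$.
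There is also one with $\Gamma(X)=\infty$ and $\varliminf \log a_X(\lambda)/\log\lambda=0$.
\end{corollary}

If $\alpha>n$ in Corollary \ref{cor:rates}, then the growth is polynomial but the contact sphere at infinity is not algebraically Stein fillable, by \cite[Theorem 1.2]{McL1}.
At the other end of the range, a bounded function $f$ gives non-zero symplectic homology of finite dimension.
The existence of such a manifold is a folk question recorded in \cite{Gan2} and \cite{CHK}.

We do not know of earlier examples with irrational growth rate or with intermediate growth.
The closest earlier results are the following.
McLean \cite{McL2} used the growth rate to show that Stein structures on Euclidean space cannot be classified by an algorithm.
Abouzaid and Seidel \cite{AS2}, and Lazarev and Sylvan \cite{LS}, prescribed how the vanishing of symplectic homology depends on the coefficient field.
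Hull and Osin \cite{HO} solved the analogous inverse problem for the conjugacy growth of finitely generated groups.
Their groups need not be finitely presented, so their theorem does not produce cotangent bundles.

Our results have limits.
The number $n_0$ is very large and we do not estimate it.
The proof needs characteristic zero, and we claim nothing over other fields.
Some countability assumption on $f$ is unavoidable, since there are only countably many finite type Stein manifolds up to symplectomorphism.
But we do not prove that every non-zero growth function has the form given in Theorem \ref{thm:general}.

Here is an outline of the proof.
The symplectic homology of a Weinstein manifold is the Hochschild homology of its wrapped Fukaya category.
This category is Calabi--Yau, and we arrange for it to be Keller's Calabi--Yau completion $\Pi_n(B)$ of an algebra $B$ that we design.

In Section \ref{section:algebra} we construct $B$.
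We write a universal machine as a matrix over a fixed algebra, in such a way that the inputs on which it does not halt form a basis of a space of morphisms.
We then turn these morphisms into Hochschild classes.
The difficulty is that the machine, and the Calabi--Yau completion itself, create exponentially many unwanted classes.
We remove all but finitely many of them with free group actions whose eigenvalues are not roots of unity.
The main example of such an action is modelled on the surfaces of Inoue \cite{Ino}.

In Section \ref{section:posets} we describe $B$-modules as representations of a finite poset satisfying some vanishing conditions.
A certain measure of the complexity of this description does not depend on $S$, and this is why $n_0$ does not.
In Section \ref{section:geometry} we turn the poset into an arrangement of hyperspheres in $S^n$.
We attach handles to $T^*S^n$ along their conormals, and we remove one cotangent fibre for each vanishing condition.
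The resulting category is computed in low degrees using sheaves, and Calabi--Yau duality determines the rest.

Finally we need to control the action.
The class belonging to a word $w$ has degree about $2|w|$, which bounds its action from below.
It is obtained from a fixed class by $|w|$ algebraic operations, which bounds its action from above.

Several ideas come from earlier work.
Anick \cite{Ani} encoded undecidable problems in finitely presented algebras and their homology.
Calabi--Yau completions of quivers appear as wrapped Fukaya categories of plumbings in \cite{EL} and \cite{KL}.
Attaching handles along conormals is taken from \cite{STW}, and removing discs in order to localize is taken from \cite{LS}.
Algebraic descriptions of the action filtration were studied by C\^ot\'e and Kartal \cite{CK}, and finiteness obstructions for dg algebras by Efimov \cite{Efi}.

\section{Main definitions and properties}

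\subsection{Differential graded algebras}

An {\it algebra} is a homologically graded dg algebra over $\Q$.
All tensor products, $\Hom$'s, limits and colimits are derived.
We write $\Mod A$ for the derived $\infty$-category of left $A$-modules and $\Perf A$ for that of perfect right $A$-modules.
We often identify $L\in\Perf A$ with the functor $L\otimes_A-$ on $\Mod A$.

We use three operations, each of which is best described by its effect on modules.
\begin{enumerate}
\item {\it Killing} finitely many objects $L\in\Perf A$. The new modules are the $A$-modules $V$ with $L\otimes_AV=0$. The new perfect modules form the idempotent completion of the Verdier quotient \cite{Nee}.
\item {\it Attaching a cell of degree $j$} along a map $L[j-1]\to L'$ in $\Perf A$. The new modules are $A$-modules $V$ with a nullhomotopy of $L[j-1]\otimes_AV\to L'\otimes_AV$.
\item The {\it one-point extension} $A[L]:=\left(\begin{smallmatrix}A&0\\L&\Q\end{smallmatrix}\right)$. The new modules consist of an $A$-module $V$, a complex $W$ and a map $L\otimes_AV\to W$.
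\end{enumerate}
The first two operations commute with each other.

An algebra is {\it finite cell} if it is quasi-isomorphic to $\Q\langle x_1,\dots,x_r\rangle$ with each $dx_i$ a polynomial in $x_1,\dots,x_{i-1}$.
A module is {\it finite cell} if it lies in the triangulated subcategory generated by the free module.
An algebra is of {\it finite type} if it is a homotopy retract of a finite cell algebra.
These are the compact objects among algebras.
They are smooth, and every smooth and proper algebra is of finite type \cite[Section 2]{TV}.

For a smooth algebra $B$ let $B^!:=\Hom_{B^e}(B,B^e)$, so that $HH_*(B,B^!)=HH^{-*}(B)$.
Put $\Theta:=B^![n-1]$.
The {\it Calabi--Yau completion} \cite{Kel} is the tensor algebra $\Pi:=\Pi_n(B):=T_B(\Theta)$.
The triangle $\Pi\otimes_B\Theta\otimes_B\Pi\to\Pi\otimes_B\Pi\to\Pi$ gives, on the level of complexes,
\begin{equation}\label{eqn:hhtensor}
HH(\Pi)=HH(B)\oplus\bigoplus_{m\geq1}\Cone\big(1-\tau:HH(B,\Theta^{\otimes_Bm})\to HH(B,\Theta^{\otimes_Bm})\big).
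\end{equation}
Here $\tau$ is the cyclic permutation, which is the identity for $m=1$.
The following lemma is in \cite[Section 4]{Kel}.

\begin{lemma}\label{lemma:localization}
Suppose that killing finitely many objects over a smooth algebra $E$ gives $B$.
Then killing the induced objects over $\Pi_n(E)$ gives $\Pi_n(B)$.
\end{lemma}
\proof of Lemma \ref{lemma:localization}.
By Morita invariance we can assume that $\Mod B\subset\Mod E$ is restriction along a map $E\to B$ with $B\otimes_EB=B$.
Dualizing this equation gives $B^!=B\otimes_EE^!\otimes_EB$.
A $\Pi_n(E)$-module is an $E$-module $V$ with a map $E^![n-1]\otimes_EV\to V$.
If $V$ is a $B$-module, this is the same as a $B$-linear map $B^![n-1]\otimes_BV\to V$.
\qed

\subsection{Wrapped Fukaya categories}

All Weinstein manifolds are of finite type with trivialized canonical bundle.
Each of them is symplectomorphic to a finite type Stein manifold \cite{CE}.
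We write $\cW(X)$ for the wrapped Fukaya category and $\cW(X,\Lambda)$ for the version with a stop $\Lambda$.
We use the usual comparisons between the different constructions of $\cW(X)$ (see \cite{CDGG}).
Until Section \ref{section:proofs} every manifold whose Fukaya category we compute has $H^1=H^2=0$, so there are no choices of grading or orientation data.
We need three known theorems.

\begin{theorem}[{\cite[Theorem 1.1]{GPS2}}]\label{thm:sheaves}
Let $Y$ be a closed real analytic manifold and $\Lambda\subset S^*Y$ a closed analytic Legendrian.
Let $\Sh_\Lambda(Y)$ be the category of sheaves with microsupport in $\Lambda$, and suppose that $\Sh_\Lambda(Y)\simeq\Mod A$.
Then $\Perf\cW(T^*Y,\Lambda)\simeq\Perf A$.
Cotangent fibres disjoint from $\Lambda$ correspond to stalk functors, and linking discs correspond to microstalk functors.
\end{theorem}

\begin{theorem}\label{thm:handles}
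Let $X'$ be obtained from a Weinstein manifold $X$ of dimension $2n\geq 10$ by attaching critical handles along a Legendrian link $\Lambda$.
Up to Morita equivalence:
\begin{enumerate}
\item $\cW(X')$ is obtained from $\cW(X,\Lambda)$ by attaching, for each component of $\Lambda$, a cell of degree $n-1$ from its linking disc to itself.
\item $\cW(X)$ is obtained from $\cW(X')$ by killing the cocores of the new handles.
\item Attaching subcritical handles, or critical handles along a loose link, does not change $\cW(X)$.
\end{enumerate}
\end{theorem}

Part (1) is the pushout formula of \cite[Section 1]{GPS1}, because $C_*(\Omega S^{n-1})$ is free on one generator of degree $n-2$.
Part (2) follows from (1) and stop removal \cite[Section 1]{GPS1}.
The subcritical case of (3) is in the same place.
The loose case follows from (2), because the cocores of such handles are zero objects (see \cite{BEE}, \cite{LS}).

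\begin{theorem}[\cite{Gan1}, \cite{CDGG}]\label{thm:cy}
For a Weinstein manifold $X$ of dimension $2n$, the category $\cW(X)$ is generated by cocores and is smooth.
Its diagonal bimodule satisfies $\cW(X)^![n]\cong\cW(X)$.
The open-closed map $HH_*(\cW(X))\to SH_*(X)$ is an isomorphism.
\end{theorem}

Here we normalize the grading of $SH_*$ so that this map has degree $0$.

\subsection{Bounds for the growth function}

Fix a Hamiltonian $H$ on $X$ which is linear at infinity.
By \cite[Section 4.1]{McL1}, up to $\asymp$ the function $a_X(\lambda)$ is the rank of $HF_*(\lambda H)\to SH_*(X)$.

\begin{lemma}\label{lemma:upper}
There is a constant $c$ such that for $\lambda\geq1$, the image of $HF_*(\lambda H)\to SH_*(X)$ lies in degrees between $-c\lambda$ and $c\lambda$.
\end{lemma}
\proof of Lemma \ref{lemma:upper}.
The $1$-periodic orbits of a small perturbation of $\lambda H$ lie in a fixed compact set.
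On this set the linearized flow of $H$ has bounded speed.
So their Conley--Zehnder indices are $O(\lambda)$.
\qed

\begin{defn}\label{defn:family}
Let $\cN$ be an $A$-bimodule.
A family of classes $x_w\in HH_*(A,\cN)$, indexed by all binary words, is {\it finitely generated} if there are a perfect bimodule $\cM$, a class $y\in HH_*(A,\cM)$ and maps $g_0,g_1:\cM\to\cM$ and $a:\cM\to\cN$ of any degrees, such that
\[x_w=a_*(g_w)_*y\]
where $g_w$ is a composition of $|w|$ maps each equal to $g_0$ or $g_1$.
\end{defn}

This property is preserved by Morita equivalences, by maps of bimodules, and by extension of scalars along a map of algebras.
It is also preserved by taking the external product with a fixed Hochschild class that has coefficients in a perfect bimodule.

\begin{lemma}\label{lemma:lower}
Let $X$ be Weinstein and let $x_w\in HH_*(\cW(X))=SH_*(X)$ be a finitely generated family.
Then there is a constant $c$ such that each $x_w$ is in the image of $HF_*(\lambda H)$ for $\lambda\geq c(|w|+1)$.
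\end{lemma}
\proof of Lemma \ref{lemma:lower}.
Let $\cW$ be the $A_\infty$ algebra of the cocores in the telescope model of \cite{AS1}.
As a vector space it is $\bigoplus_{j\geq1}CF(jH)[q]$ with $q^2=0$.
Give $CF(jH)$ weight $j$ and give $q$ weight $1$.
The operations of \cite{AS1} count curves whose slope at the output is the sum of the slopes at the inputs, plus at most one for each $q$.
So they do not increase the total weight.
The open-closed map in this model \cite{RS} is defined in the same way.
So it sends a Hochschild cycle of total weight at most $\lambda$ into the image of $HF_*(\lambda H)$.
Hence it is enough to represent $x_w$ by a cycle of weight $O(|w|+1)$.

Let $\mathbb A$ be the cobar construction of the bar construction of $\cW$.
It is a non-unital dg algebra, filtered by weight.
The canonical $A_\infty$ map $\cW\to\mathbb A$ preserves the filtration.
It is a quasi-isomorphism on associated graded objects, because there it is the same construction applied to $\operatorname{gr}\cW$.
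So it induces a filtered quasi-isomorphism of Hochschild complexes, and we can work with $\mathbb A$.

Let $\mathbb A^+$ be $\mathbb A$ with a unit adjoined.
Since $\mathbb A$ is homologically unital, it is a direct factor of $\mathbb A^+$ up to quasi-isomorphism.
So the bimodule $\cM$ of Definition \ref{defn:family} is a homotopy retract of a semi-free bimodule $\mathbb A^+\otimes U\otimes\mathbb A^+$ with $U$ finite dimensional.
By composing with the retraction and the inclusion, we can assume that $\cM$ is equal to this bimodule and that $g_0,g_1,a$ are strict maps.

Give weights to a basis of $U$, in order, so that the differential of $\cM$ does not increase weight.
The maps $g_0,g_1,a$ are determined by their values on $U$.
So they increase weight by at most a constant.
Applying them to a fixed cycle representing $y$ in $\bigoplus_{j\geq0}\cM\otimes\mathbb A^{\otimes j}$ gives the cycle we want.
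\qed

\section{Growth rate algebra}\label{section:algebra}

\subsection{Crossed products}

\begin{lemma}\label{lemma:finitetype}
\begin{enumerate}
\item A tensor product of two finite type algebras is of finite type.
\item If $A$ is of finite type and $\psi$ is an automorphism of $A$, then $A\rtimes_\psi\Z$ is finite cell.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lemma:finitetype}.
Let $A$ be of finite type.
The algebra $A\otimes\Q\langle x\rangle$ is the tensor algebra of a shift of the perfect bimodule $A$, so it is compact.
The tensor product of $A$ with a finite cell algebra is an iterated pushout of such algebras and copies of $A$.
Passing to retracts gives (1).

Part (2) is Mather's mapping torus trick \cite{Mat}.
For any endomorphism $\psi$ of $A$, let $A\{\psi\}$ be the algebra whose modules are $A$-modules $V$ with an isomorphism $V\to\psi^*V$.
For an automorphism this is $A\rtimes_\psi\Z$.
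If $A$ is finite cell then so is $A\{\psi\}$: we add a generator $s$, one cell for each generator $x_i$ to make $s$ a map of modules, and four cells to contract the cone of $s$.
In general choose $i:A\to A'$ and $r:A'\to A$ with $A'$ finite cell and $ri\simeq\operatorname{id}$.
For any two functors $G$ and $G'$ in opposite directions, the categories of fixed objects of $GG'$ and $G'G$ are equivalent.
Hence $A\{\psi\}\simeq A\{\psi ri\}\simeq A'\{i\psi r\}$.
\qed

\begin{lemma}\label{lemma:free}
Let a group $G$ act on a smooth algebra $A$.
Suppose that $R\subset A$ is a $G$-invariant central subalgebra of degree $0$ cycles, and that for each $\gamma\neq1$ there is an $r\in R$ with $\gamma(r)-r$ invertible.
Let $\cN$ be a $G$-equivariant $A$-bimodule on which the two actions of $R$ agree.
Then
\begin{align*}
HH^*(A\rtimes G,\cN\rtimes G)&=H^*(G;HH^*(A,\cN)),\\
HH_*(A\rtimes G,\cN\rtimes G)&=H_*(G;HH_*(A,\cN)),
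\end{align*}
where the right hand sides are hyper(co)homology groups.
\end{lemma}
\proof of Lemma \ref{lemma:free}.
The formulas are always true if on the right we replace $\cN$ by $\cN\rtimes G=\bigoplus_\gamma\cN\gamma$, with $G$ acting by conjugation.
Since $A$ is smooth, both Hochschild functors commute with this direct sum.
Left and right multiplication by a central element $r$ induce the same map on the Hochschild groups of $\cN\gamma$.
So $\gamma(r)-r$ acts on them by zero, and they vanish for $\gamma\neq1$.
\qed

The next algebra will be used to remove the terms with $m\geq2$ from (\ref{eqn:hhtensor}).

\begin{lemma}\label{lemma:inoue}
There is a non-zero finite cell algebra $I$ such that:
\begin{enumerate}
\item $HH_*(I)$ and $HH^*(I)$ are finite dimensional.
\item $HH_*(I,(I^!)^{\otimes_Im})=0$ for all $m\geq2$.
\item The class of the free module in $K_0(\Perf I)$ is zero.
\end{enumerate}
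\end{lemma}
\proof of Lemma \ref{lemma:inoue}.
Let $\F=\Q(\sqrt5)$, $\mu=(3+\sqrt5)/2$ and $O=\Z[\mu]$.
Then $\mu$ is a unit of norm $1$.
Define $\F$-linear automorphisms of $R:=\F[z_1,z_2]$ by
\[\tau_b(z_1,z_2)=(z_1+b,z_2)\quad(b\in O),\qquad s(z_1,z_2)=(\mu z_1,z_2+1).\]
We have $s\tau_bs^{-1}=\tau_{\mu^{-1}b}$, so they generate a group $G=O\rtimes\Z$.
It is the fundamental group of a closed orientable aspherical $3$-manifold.
It satisfies the hypothesis of Lemma \ref{lemma:free}, with $r=z_1$ or $r=z_2$.
Let $I_0:=R\rtimes G$ and $I:=\End_{I_0}(I_0\oplus I_0[1])$.
Then (3) holds.
The algebra $I$ is obtained from the smooth and proper algebra $\End_\F(\F\oplus\F[1])$ by tensoring with $\Q[z_1,z_2]$ and taking three crossed products with $\Z$.
So it is finite cell by Lemma \ref{lemma:finitetype}.
By Morita invariance it is enough to prove (1) and (2) for $I_0$.

The diagonal bimodule of $I_0$ is induced from the $R^e\rtimes G$-module $R$.
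We have $R^!=\omega^{-1}[-2]$, where $\omega^{-1}=R\,\partial_1\wedge\partial_2$, and $H^*(G;\Q G)=\Q$ in degree $3$.
Hence $I_0^!=(\omega^{-1}\rtimes G)[-5]$.
By Lemma \ref{lemma:free}, for every $m\geq0$ we get up to shift
\begin{equation}\label{eqn:inoue}
HH_*(I_0,(I_0^!)^{\otimes m})\cong HH^*(I_0,(I_0^!)^{\otimes(m-1)})\cong H^*\big(G;\Lambda(\partial_1,\partial_2)\otimes\omega^{1-m}\big).
\end{equation}
Let $R(j)$ be $R$ with the action of $s$ multiplied by $\mu^j$.
Since $s$ multiplies $\partial_1$ by $\mu^{-1}$ and fixes $\partial_2$, the coefficient module in (\ref{eqn:inoue}) is a sum of two copies of $R(1-m)$ and two copies of $R(-m)$.
So it is enough to show that $H^*(G;R(j))$ is finite dimensional for all $j$ and zero for $j<0$.

The map $\tau_1-1$ on $\F[z_1]$ is surjective with kernel $\F$.
So $H^*(O;\F[z_1])=H^*(O/\Z;\F)$ has dimension one over $\F$ in degrees $0$ and $1$.
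This also shows that $H^1(O;\F[z_1])$ is a quotient of $H^1(O;\F)=\Hom(O,\F)$.
The kernel is spanned by the coboundary of $z_1$, which has $s$-eigenvalue $\mu$.
As $s$ has determinant $1$ on $\Hom(O,\F)$, it acts on $H^1(O;\F[z_1])$ by $\mu^{-1}$.
Hence $H^*(O;R(j))$ consists of two copies of $\F[z_2]$, on which $s$ acts by translation multiplied by $\mu^j$ and by $\mu^{j-1}$.
The map $\mu^i\cdot(\text{translation})-1$ on $\F[z_2]$ is bijective if $i\neq0$.
If $i=0$ it is surjective with kernel $\F$.
So $H^*(G;R(j))$ is $\F$ for $j=0,1$ and zero otherwise.
\qed

The next lemma will be used to remove the Hochschild classes of the machine.

\begin{lemma}\label{lemma:embedding}
Let $C_0$ be a one-point extension of a finite cell algebra along a finite cell module.
Then there is a finite cell algebra $C$ and an exact functor $\Phi:\Perf C_0\to\Perf C$ such that:
\begin{enumerate}
\item $HH_*(C)$ and $HH^*(C)$ are finite dimensional.
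\item $\Hom(\Phi L,\Phi L')\cong\Hom(L,L')\otimes\Lambda(\xi_1,\xi_2)$, and $\Phi(f)=f\otimes1$.
\item Every $\Phi L$ is a finite cell module.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lemma:embedding}.
We can assume that $C_0$ is freely generated over $\Q\times\Q$ by $x_1,\dots,x_r$, with $dx_i$ a polynomial in the earlier generators.
Give the $x_i$ positive weights, in order, so that no monomial in $dx_i$ has larger weight than $x_i$.
Make the differential homogeneous using a central variable $h$ of weight $1$ and degree $0$.
We get an algebra $\widetilde C$ with finite dimensional weight spaces, with $\widetilde C/(h-1)=C_0$ and $\widetilde C[h^{-1}]\cong C_0[h^{\pm1}]$.
It is an iterated pushout of tensor products of finite type algebras with $\Q[h]$, so it is of finite type.
Its diagonal bimodule is resolved by finitely many weight graded projective bimodules.
Hence $HH_*(\widetilde C)$ and $HH^*(\widetilde C)$ are direct sums of finite dimensional weight spaces.

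Let a generator $s$ of $\Z$ act on $\widetilde C[t]$ by $2^j$ on the weight $j$ part of $\widetilde C$, and by $t\mapsto t+1$.
Put $C:=\widetilde C[t]\rtimes\Z$.
This is finite cell by Lemma \ref{lemma:finitetype}.
We apply Lemma \ref{lemma:free} with $R=\Q[t]$.
The Hochschild groups of $\widetilde C[t]$ are those of $\widetilde C$ tensored with two copies of $\Q[t]$.
The map $s-1$ is bijective in non-zero weights.
In weight zero it is surjective with finite dimensional kernel.
This proves (1).

Let $\Phi$ be restriction along $\widetilde C[t]\to\widetilde C[t]/(h-1,t)=C_0$ followed by induction to $C$.
It preserves perfect modules since $h-1,t$ is a central regular sequence.
The space $\Hom(\Phi L,\Phi L')$ is the sum over $j\in\Z$ of the spaces of $\widetilde C[t]$-linear maps from $L$ to the twist of $L'$ by $s^j$.
For $j\neq0$ these vanish, as $t$ acts by different scalars on the two modules.
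For $j=0$ we can invert $h$, and then (2) is the K\"unneth formula.

Finally, $\Phi L$ is the cone of an endomorphism of a perfect module $L_1$, namely multiplication by $t$ on the module induced from $L[t]$.
Choose $L_2$ so that $L_1\oplus L_2$ is finite cell, and extend the endomorphism by the identity of $L_2$.
This proves (3).
\qed

\subsection{A universal machine}

A {\it machine} has finitely many states, two stacks of letters $0,1$, and finitely many counters.
Two of the counters are called {\it program counters}.
At each step it reads its state, the top of each stack (which may be empty), and which counters are zero.
It then either halts, or changes state and does at most one of the following:
\begin{enumerate}
\item It moves the top letter of one stack to the other stack.
\item It moves one unit from one program counter to the other.
\item It adds $1$ to, or subtracts $1$ from, one of the other counters.
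\end{enumerate}
A {\it configuration} is a state together with the contents of the stacks and counters.
Two things never change: the sum $k$ of the program counters, and the word $w$ obtained by placing the stacks top to top.
We call $(k,w)$ the {\it type} of the configuration.
The {\it standard configuration} of this type is in the initial state, with $w$ on the first stack, $k$ in the first program counter, and everything else empty.

Counter machines can simulate Turing machines \cite{Min}.
So there is a machine $\mathcal U$ such that every co-enumerable set is one of the sets
\[S_k:=\{w:\mathcal U\text{ does not halt from the standard configuration of type }(k,w)\}.\]
We need a machine which also behaves well when started in any other configuration.

\begin{lemma}\label{lemma:machine}
There is a machine with no periodic configuration and with the following properties.
If $w\notin S_k$, it halts from every configuration of type $(k,w)$.
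If $w\in S_k$, it does not halt from the standard configuration, and every other trajectory of type $(k,w)$ either halts or merges with this one.
\end{lemma}
\proof of Lemma \ref{lemma:machine}.
Add two counters $c,c'$ to $\mathcal U$ and repeat the following two phases forever.
In the first phase, while $c>0$, move one unit from $c$ to $c'$ and run one step of $\mathcal U$, halting if $\mathcal U$ halts.
In the second phase, return $\mathcal U$ to the standard configuration of the current type, move all of $c'$ to $c$, and add $1$ to $c$.

Let $\sigma_j$ be the start of the first phase with $\mathcal U$ in its standard configuration, $c=j$ and $c'=0$.
Each phase ends after finitely many steps wherever it is entered.
So every trajectory halts or reaches some $\sigma_j$.
From $\sigma_j$ the machine halts if $\mathcal U$ halts within $j$ steps, and otherwise it reaches $\sigma_{j+1}$.
The lemma follows.
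\qed

We now write this machine as a matrix.
For $r=1,2$ let $T_r$ be the algebra with generators $a_i,b_i$ $(0\leq i<r)$ and relations $b_ia_j=\delta_{ij}$.
The words $b_ia_j$ have no overlaps, so attaching one cell for each relation gives a resolution.
Hence $T_r$ is finite cell.
The element $e_r:=1-\sum a_ib_i$ is an idempotent with $e_rT_re_r=\Q$.
The left module $T_re_r$ has a basis indexed by words in the $a_i$.
On it $a_i$ adds a letter and $b_i$ removes one, while $a_ib_i$ and $e_r$ test the top letter.

Let $D_0$ be the tensor product of a copy of $T_2$ for each stack and a copy of $T_1$ for each counter.
Let $e\in D_0$ be the product of the idempotents.
For the stacks we put $a_i$ in degree $2$ and $b_i$ in degree $-2$, and for the counters we use degree $0$.
If there are $q$ states then $(D_0e)^q$ has a basis consisting of the configurations.
There is a $q\times q$ matrix $\mathsf T$ over $D_0$ of degree $0$ which sends each configuration to the next one, or to zero if the machine halts.

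Let $u$ be the automorphism of $D_0$ which multiplies the generators $a_0,b_0$ of both program counters by $\frac12$ and $2$ respectively, and fixes the other generators.
Let $D:=D_0\rtimes_u\Z$, which is finite cell by Lemma \ref{lemma:finitetype}.
In $D$ the element $u$ commutes with $e$ and with $\mathsf T$.
We define two objects of $\Perf D$:
\begin{itemize}
\item $M$ is the total complex of the square formed by the commuting endomorphisms $1-\mathsf T$ and $u-1$ of $D^q$.
\item $E_k$ is the cone of $u-2^k:eD\to eD$.
\end{itemize}
Let $V_k$ be the graded vector space with basis $S_k$, where $w$ has degree $2|w|$.

\begin{lemma}\label{lemma:hom}
The homology of $\End(E_k)$ is two dimensional, and the homology of $\Hom(E_k,M)$ is a sum of two shifts of $V_k$.
There are maps $c:E_k\to D$, $g_0,g_1:D\to D$ and $b:D\to M$, of suitable degrees, such that the maps
\[\zeta_w:=b\,g_{w_1}\cdots g_{w_{|w|}}\,c\qquad(w\in S_k)\]
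are linearly independent in homology.
\end{lemma}
\proof of Lemma \ref{lemma:hom}.
The first statement holds because $eDe=\Q[u^{\pm1}]$.
Up to shift, $\Hom(E_k,D)$ is $De/De(u-2^k)\cong D_0e$.
The element $u$ acts on a configuration of type $(k',w)$ by $2^{k-k'}$.
So $\Hom(E_k,M)$ is a sum of two shifts of the cone of $1-\mathsf T$, acting on the span of the configurations with $k'=k$.

If $1-\mathsf T$ killed a non-zero finite sum of configurations, the machine would permute the support of this sum.
There are no periodic configurations, so $1-\mathsf T$ is injective.
Its cokernel is obtained by identifying each configuration with the next one and setting the halting ones to zero.
By Lemma \ref{lemma:machine}, the standard configurations with $w\in S_k$ form a basis of this cokernel.

Let $c$ correspond to $e\in D_0e$.
Let $g_i$ be left multiplication by the generator $a_i$ of the first stack.
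Let $b$ be left multiplication by $a_0^k$ for the first program counter, followed by the inclusion of the summand of the initial state in the last term of $M$.
Then $\zeta_w$ is the class of the standard configuration of type $(k,w)$.
\qed

\subsection{The algebras $B_k$}

Let $C_0:=D[M]$, and let $E'\in\Perf C_0$ be the projective module of the new idempotent.
We view $\Perf D$ as a full subcategory of $\Perf C_0$.
Then
\[\End(E')=\Q,\qquad\Hom(E',E_k)=0,\qquad\Hom(E_k,E')=\Hom_D(E_k,M).\]
Apply Lemma \ref{lemma:embedding} to $C_0$ to get $C$ and $\Phi$.
Put $L':=\Phi(eD)$ and $L'':=\Phi(E')$, and write $u$ also for the induced endomorphism of $L'$.
None of this depends on $k$.
We define
\begin{equation}\label{eqn:bk}
L_k:=\Cone(u-2^k:L'\to L')\oplus L'',\qquad C_k:=C[L_k],\qquad B_k:=C_k\otimes I,
\end{equation}
where $I$ is the algebra from Lemma \ref{lemma:inoue}.

\begin{theorem}\label{thm:algebra}
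For all $k$ and $n$, the space $HH_*(\Pi_n(B_k))$ is non-zero and has the following properties.
\begin{enumerate}
\item There is a constant $c$ such that its total dimension in degrees between $-\lambda$ and $\lambda$ is at most $c(1+S_k(\lambda+c))$.
\item It contains a finitely generated family $x_w$ such that the linear relations among the $x_w$ with $w\in S_k$ form a finite dimensional space.
\end{enumerate}
\end{theorem}
\proof of Theorem \ref{thm:algebra}.
We have $L_k=\Phi(E_k\oplus E')$.
By Lemmas \ref{lemma:embedding} and \ref{lemma:hom}, the homology of $\End(L_k)$ is the sum of a finite dimensional space and eight shifts of $V_k$.

Let $v\in C_k$ be the new idempotent.
There is a triangle of bimodules
\[C_kv\otimes L_k\to C_k\otimes_{C\times\Q}C_k\to C_k.\]
It shows that $C_k$ is smooth and that $HH_*(C_k)=HH_*(C)\oplus\Q$.
It also gives Happel's exact sequence \cite{Hap}:
\[HH^*(C)\oplus\Q\to H^*\End(L_k)\xrightarrow{\ \delta\ }HH^{*+1}(C_k)\to HH^{*+1}(C)\oplus\Q.\]
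So $HH_*(C_k)$, and the kernel and cokernel of $\delta$, are finite dimensional.

By the K\"unneth formula and Lemma \ref{lemma:inoue}, the terms with $m\geq2$ in (\ref{eqn:hhtensor}) vanish for $B=B_k$.
Hence $HH_*(\Pi_n(B_k))$ is the sum of the finite dimensional space $HH_*(C_k)\otimes HH_*(I)$ and two shifts of $HH^{-*}(C_k)\otimes HH^{-*}(I)$.
This is non-zero, and (1) follows.

For $L\in\Perf C$ let $\cM_L:=L^\vee\otimes vC_k$, where $L^\vee:=\Hom_{C_k}(L,C_k)$.
This is a perfect bimodule, contravariant in $L$, and $HH(C_k,\cM_L)=\Hom_C(L,L_k)$.
The dual of the triangle above gives a bimodule map $\cM_{L_k}\to C_k^![1]$, and this map induces $\delta$.
View $\zeta_w$ as an endomorphism of $E_k\oplus E'$.
It is obtained from the fixed map $b$ by precomposing with $|w|$ of the maps $g_0,g_1$ and then with $c$.
So $\delta\Phi(\zeta_w)$ is a finitely generated family in $HH_*(C_k,C_k^!)$, with $\cM=\cM_{\Phi D}$.

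Take the external product with $1\in HH^0(I)=HH_0(I,I^!)$.
Then map to $HH_*(\Pi_n(B_k))$ using the inclusion of $\Theta$ in $\Pi_n(B_k)$.
The result is a finitely generated family $x_w$.
These last two maps are injective, by the K\"unneth formula and (\ref{eqn:hhtensor}).
Since $\Phi$ is injective and $\ker\delta$ is finite dimensional, we get (2).
\qed

\section{Presentations by posets}\label{section:posets}

Let $P$ be a finite poset and let $\Rep(P)$ be the category of functors from $P$ to complexes.
This is the category of left modules over the incidence algebra of $P$, and we write $\Perf P$ for the perfect right modules.
A {\it downset} is a subset $T$ which contains $\dn p:=\{q\leq p\}$ for each $p\in T$.
We write $F[T]:=\colim_TF$.
As an object of $\Perf P$, the functor $F\mapsto F[T]$ is the module which is $\Q$ on $T$ and $0$ elsewhere.
For example $F[\dn p]=F(p)$, and the classes $y_p$ of these {\it evaluations} form a basis of $K_0(P):=K_0(\Perf P)$.

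\begin{defn}
A {\it presentation} is a finite poset $P$ with a finite set $\cK$ of downsets.
Let $\Rep(P,\cK)$ consist of those $F$ with $F[T]=0$ for all $T\in\cK$.
\begin{itemize}
\item It is a presentation {\it of} an algebra $B$ if $\Rep(P,\cK)\simeq\Mod B$.
\item It has {\it width at most $d$} if $P$ can be coloured with $d$ colours so that the colouring is injective on each $\dn p$ and on each $T\in\cK$.
\item It is {\it spanning} if the classes of the elements of $\cK$ generate $K_0(P)$.
\item It is {\it extended} by $(P',\cK')$ if $P$ is a downset of $P'$ and $\cK\subset\cK'$.
\end{itemize}
\end{defn}

The aim of this section is to prove:

\begin{theorem}\label{thm:width}
There is an integer $d$ such that every $B_k$ has a spanning presentation of width at most $d$.
\end{theorem}

We need three preliminary lemmas.

\begin{lemma}\label{lemma:naming}
Let $\phi\in\Perf P$.
There is an extension $(P',\cK')$ of $(P,\emptyset)$ and a downset $T\subset P'$ such that:
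\begin{enumerate}
\item Restriction $\Rep(P',\cK')\to\Rep(P)$ is an equivalence.
\item On $\Rep(P',\cK')$, the functor $F[T]$ is a shift of $\phi$, and each evaluation is zero or is an evaluation at an element of $P$.
\item The quotient of $K_0(P')$ by the classes of $\cK'$ is $K_0(P)$, and $T$ has class $\pm[\phi]$ in it.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lemma:naming}.
Let $P^\infty$ be $P$ with a new largest element $\infty$.
Consider finite simplicial complexes $\Delta$ whose simplices $\sigma$ have labels $\ell(\sigma)\in P^\infty$, with $\ell(\sigma)\geq\ell(\sigma')$ whenever $\sigma\subset\sigma'$.
Let $\Delta(p)$ be the subcomplex $\{\ell\geq p\}$, and assume that $\Delta(\infty)$ is contractible.
Then $p\mapsto C_*(\Delta(p),\Delta(\infty))$ is an object $\phi_\Delta\in\Perf P$.

We claim that $\phi$ is a shift of some $\phi_\Delta$.
The module $\phi$ is built from shifts of evaluations by finitely many cones, so we use induction, starting with a point labelled $\infty$.
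Suspending $\Delta$, with both poles labelled $\infty$, shifts $\phi_\Delta$ by one.
The next attaching map is a class in the reduced rational homology of some $\Delta(p)$.
After enough suspensions, a non-zero multiple of this class is represented by a simplicial map from a sphere, by the stable rational Hurewicz theorem.
Taking a non-zero multiple does not change the cone.
So we attach the mapping cone of this map and label the new simplices by $p$.
This proves the claim.

Let $J$ be the set of simplices of $\Delta$ ordered by reverse inclusion.
If $F\in\Rep(P^\infty)$ and $F(\infty)=0$, then $\colim_JF\circ\ell=\phi_\Delta\otimes F$.
Let $J':=J\sqcup P$, and let $\pi:J'\to P^\infty$ be $\ell$ on $J$ and the inclusion on $P$.
Order $J'\sqcup P^\infty$ by adding the relations $a<p$ for $a\in J'$ and $\pi(a)\leq p$.
For each $a\in J'$ adjoin a maximal element $z_a$ with $\dn z_a=\dn a\cup\{z_a\}$.
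This is our poset $P'$.
We identify $P$ with its copy in $J'$, which is a downset.
We let $T:=J$, and let $\cK'$ consist of
\[\dn\infty,\qquad\dn z_a,\qquad\dn z_a\cup\dn\pi(a)\qquad(a\in J').\]
The conditions say that $F(\infty)=0$, that $F(z_a)=0$, and that $F(a)\to F(\pi(a))$ is an isomorphism.
This gives (1) and (2).
The classes of these downsets are $y_\infty$, $y_{z_a}$ and $y_{z_a}+y_{\pi(a)}-y_a$, which gives (3).
\qed

Given a presentation $(P,\cK)$ of $B$, we call an object of $\Perf B$ {\it visible} if it comes from $\Perf P$.
By \cite{Nee} the visible objects form a full triangulated subcategory of $\Perf B$, equivalent to the Verdier quotient of $\Perf P$ by $\cK$.

\begin{lemma}\label{lemma:operations}
Suppose that $B'$ is obtained from $B$ by killing a visible object, by a one-point extension along a visible object, or by attaching a cell between visible objects.
Then $B'$ has a presentation extending $(P,\cK)$, such that restriction to $P$ is the forgetful functor.
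\end{lemma}
\proof of Lemma \ref{lemma:operations}.
By Lemma \ref{lemma:naming} we can assume that a shift of any given visible object is $F[T]$.
To kill it, we add $T$ to $\cK$.
For the one-point extension, we add a new maximal element whose predecessors are the elements of $T$.
A nullhomotopy of $f:L\otimes V\to L'\otimes V$ is the same as a complex $W$ and a map $\Cone(f)\to W$ whose restriction to $L'\otimes V$ is an isomorphism.
So attaching a cell is a one-point extension followed by killing the cone of $L'\otimes V\to W$, which is visible.
\qed

\begin{lemma}\label{lemma:finitecell}
Every finite cell algebra $B$ has a presentation whose visible objects are exactly the finite cell modules.
If the free module has class zero in $K_0(\Perf B)$, then the presentation can be chosen to be spanning.
\end{lemma}
\proof of Lemma \ref{lemma:finitecell}.
Start with a one element poset and attach the cells of $B$ using Lemma \ref{lemma:operations}.
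At every stage each evaluation is zero or a shift of the free module.
This proves the first statement.

By Thomason's theorem \cite{Tho}, $K_0$ of the visible objects injects into $K_0(\Perf B)$.
It is generated by the free module, so under our hypothesis it is zero.
It is also the quotient of $K_0(P)$ by the classes of the objects in the thick subcategory generated by $\cK$.
So finitely many such objects generate $K_0(P)$.
We kill them as in Lemma \ref{lemma:operations}.
This does not change the category, and the result is spanning by Lemma \ref{lemma:naming}(3).
\qed

\proof of Theorem \ref{thm:width}.
We first deal with $C_k$.
Suppose that a poset is a union of two downsets.
Then its category of representations is the fibre product of theirs over that of the intersection.
So gluing presentations along a common downset gives the fibre product of the categories.

Choose a presentation $P_C$ of $C$ as in Lemma \ref{lemma:finitecell}.
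The modules $L'$ and $L''$ are visible.
By Lemma \ref{lemma:operations} we can choose the following four presentations, independently of $k$.
\begin{enumerate}
\item An extension $P_y$ of $P_C$, describing a $C$-module $V$ with an endomorphism $y$ of the complex $L'\otimes_CV$.
\item An extension $P_0$ of $P_y$, which adds a homotopy $y\simeq0$.
\item An extension $P_1$ of two copies of $P_y$ glued along $P_C$, which adds a homotopy $y'\simeq y+1$ between the two endomorphisms.
\item An extension $P_2$ of $P_y$, which adds a complex $W$ and a map
\[\Cone(u-y)\oplus(L''\otimes_CV)\to W.\]
\end{enumerate}
Glue $2^k+1$ copies of $P_y$ along $P_C$.
Attach $P_0$ to the first copy, a copy of $P_1$ to each consecutive pair, and $P_2$ to the last copy.
The endomorphisms and homotopies form a contractible space of choices, and the last endomorphism is $2^k$.
So by (\ref{eqn:bk}) this is a presentation $(P,\cK)$ of $C_k$.

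Each $\dn p$ and each element of $\cK$ lies in one of the pieces.
Colour an element by its position in the model piece where it was introduced, using separate sets of colours for the even and odd copies of $P_y$.
This bounds the width independently of $k$.

Now let $(P',\cK')$ be a spanning presentation of $I$, which exists by Lemmas \ref{lemma:inoue} and \ref{lemma:finitecell}.
Take the poset $P\times P'$, with the downsets $T\times\dn p'$ for $T\in\cK$, $p'\in P'$ and the downsets $\dn p\times T'$ for $p\in P$, $T'\in\cK'$.
This is a presentation of $C_k\otimes I$.
It is spanning, and its width is at most the product of the two widths.
\qed

\section{Weinstein manifolds from presentations}\label{section:geometry}

In this section we will prove:

\begin{theorem}\label{thm:realization}
Let $B$ be an algebra with a spanning presentation $(P,\cK)$ of width at most $d$, where $d\geq1$.
For every $n\geq8d+4$ there is a Weinstein manifold $X$ diffeomorphic to $\R^{2n}$ with $\Perf\cW(X)\simeq\Perf\Pi_n(B)$.
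\end{theorem}

We fix a colouring $\chi:P\to\{1,\dots,d\}$, and we put $l:=n-3d-1\geq5d+3$.
Let $P^+$ be $P$ with a new smallest element $o$, and let $E$ be the incidence algebra of $P^+$.
For a downset $T\subset P$ we write $T^+:=T\cup\{o\}$.
Chains in $P^+$ have at most $d+1$ elements.
So ordinary $E$-modules, and also the diagonal bimodule, have projective dimension at most $d$.

\subsection{An arrangement of hyperspheres}

Let $\cF$ be the family of downsets of $P$ which are contained in some $\dn p$ or in some element of $\cK$.
For a function $\sigma:P\to\{+,0,-\}$ put $T(\sigma):=\sigma^{-1}(+)$ and $A(\sigma):=\sigma^{-1}(0)$.
Let $\cS$ be the set of those $\sigma$ with $T(\sigma)\cup A'\in\cF$ for all $A'\subset A(\sigma)$.
We write $\sigma\leq\sigma'$ if $\sigma'$ is obtained from $\sigma$ by changing some zeros to signs.
We identify $T\in\cF$ with the element of $\cS$ which is $+$ on $T$ and $-$ elsewhere.

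\begin{lemma}\label{lemma:sphere}
There is a real analytic manifold $Y\cong S^n$ containing transversely intersecting cooriented analytic hypersurfaces $H_p\cong S^{n-1}$, $p\in P$, such that:
\begin{enumerate}
\item The strata $Y_\sigma$ of this arrangement are indexed by the poset $\cS$, where $\sigma(p)$ records the side of $H_p$ on which $Y_\sigma$ lies.
\item Every stratum is $(l-1)$-connected.
\item There is a submanifold $K^\circ\subset Y$, transverse to the strata, which meets each stratum in a contractible set.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lemma:sphere}.
Let $Z\subset[-1,1]^P$ be the union over $\sigma\in\cS$ of the cubes on which $z_p=\pm1$ whenever $\sigma(p)=\pm$.
It is a polyhedron of dimension at most $d$.
For $\sigma\in\cS$ let $\overline Z_\sigma\subset Z$ be the subset where $z_p\geq0$, $z_p=0$ or $z_p\leq0$ according to $\sigma(p)$.
It is star shaped about the centre of the cube of $\sigma$.

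The space $Z$ is contractible: push the coordinates down to $-1$ one at a time, dealing with larger elements of $P$ first.
Doing this only for the elements outside $\dn p$ shows that $Z\cap\{z_p=0\}$ is also contractible.

At any point of $Z$, the elements $p$ with $z_p>-1$ have different colours.
For each colour $i$ let $x_i$ be the largest of $-1$ and the $z_p$ with $\chi(p)=i$.
Combine $x_1,\dots,x_d$ with a piecewise linear embedding of $Z$ in $\R^{2d+1}$.
This embeds $Z$ in $\R^{3d+1}$ so that the $x_i$ are the first $d$ coordinates.
The set $Z\cap\{x_i=0\}$ is the disjoint union of the sets $Z\cap\{z_p=0\}$ with $\chi(p)=i$.
The intersection of $Z$ with a closed face of the arrangement $\{x_1\cdots x_d=0\}$ is a disjoint union of sets $\overline Z_\sigma$, and each $\sigma$ occurs for exactly one face.

Choose a proper semialgebraic $C^2$ function $\rho\geq0$ on $\R^{3d+1}$ with zero set $Z$ \cite[Appendix C]{DM}.
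For small $\epsilon>0$ let $K:=\{\rho\leq\epsilon\}$.
Then $\epsilon$ is a regular value of $\rho$ on every intersection of the hyperplanes $x_i=0$.
Also $Z\subset K$ is a homotopy equivalence, and it remains so after intersecting with any one of these hyperplanes or closed faces \cite{Dur}.
Hence $K$ is contractible, the components of the hypersurfaces $K\cap\{x_i=0\}$ are contractible and indexed by $P$, and the strata $K_\sigma$ are contractible and indexed by $\cS$.
All of this is preserved if we replace $\rho$ near $K$ by a $C^1$ close polynomial.

Define
\[Y:=\{(x,y)\in K\times\R^{l+1}:\rho(x)+|y|^2=\epsilon\},\]
and let $H_p$ and $Y_\sigma$ be the preimages of the hypersurfaces and strata of $K$.
The set $\{y=0\}$ has codimension $l+1$ in $Y_\sigma$, and its complement is homotopy equivalent to $S^l$.
So $Y_\sigma$ is $(l-1)$-connected.
For the same reason $Y$ and $H_p$ are simply connected.
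They bound contractible manifolds, given by $\rho+|y|^2\leq\epsilon$, so they are standard spheres by the $h$-cobordism theorem.
For $K^\circ$ we take the points where $y$ is a positive multiple of the first basis vector.
\qed

Let $\Lambda_p\subset S^*Y$ be the lift of $H_p$ given by the covector $-dx_{\chi(p)}$.
These Legendrian spheres are disjoint.
Let $\Lambda$ be their union, and let $X'$ be obtained from $T^*Y$ by attaching handles along $\Lambda$.

\subsection{Sheaves}

Let $\mathcal B\subset\Rep(\cS)$ be the full subcategory of functors $F$ satisfying:
\begin{enumerate}
\item[(i)] Changing a $0$ to a $-$ induces an isomorphism.
\item[(ii)] Changing two zeros to $+$ in either order gives a pushout square.
\end{enumerate}

\begin{lemma}\label{lemma:combinatorial}
There is an equivalence $\mathcal B\simeq\Rep(P^+)$, under which evaluation at $\sigma\in\cS$ becomes the functor $F\mapsto F[T(\sigma)^+]$.
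\end{lemma}
\proof of Lemma \ref{lemma:combinatorial}.
For $p\in P$ let $G_p$ be the functor equal to $\Q$ where $\sigma(p)=+$ and $0$ elsewhere.
Let $G_o$ be the constant functor $\Q$.
These are compact objects of $\mathcal B$.
We will show that $\Hom(G_p,F)=F(\dn p)$ and $\Hom(G_o,F)=F(\emptyset)$ for $F\in\mathcal B$.

Let $T$ be $\dn p$ or $\emptyset$.
For a downset $T'\supset T$ let $\cS(T')$ consist of those $\sigma$ with $T\subset T(\sigma)$ and $T(\sigma)\cup A(\sigma)\subset T'$.
The space of morphisms in question is the limit of $F$ over $\cS(P)$, and $\cS(T)=\{T\}$.
So it is enough to show that the limit is unchanged when we remove from $T'$ a maximal element $q\notin T$.

Let $\cS'\subset\cS(T')$ be the subset where $\sigma(q)\neq+$.
Since $q$ is maximal in $T'$, changing $\sigma(q)$ from $+$ to $0$ defines a right adjoint to this inclusion.
So the limits over $\cS(T')$ and $\cS'$ agree.
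Changing $\sigma(q)$ from $0$ to $-$ defines a left adjoint $\cS'\to\cS(T'\setminus q)$ to the inclusion.
By (i), $F|_{\cS'}$ is pulled back along this map.
So the limits over $\cS'$ and $\cS(T'\setminus q)$ agree as well.

It follows that $\Hom(G_q,G_p)$ is $\Q$ if $p\leq q$ in $P^+$ and is zero otherwise.
Suppose that $F$ is right orthogonal to all the $G_p$.
Then $F(T)=0$ if $T$ is empty or has one maximal element.
If $T$ has two maximal elements, then by (i) and (ii) the complex $F(T)$ is a pushout of values of $F$ on smaller downsets.
So $F=0$ by induction.
Hence the $G_p$ generate $\mathcal B$, and we get the equivalence.
Evaluation at $\sigma$ sends $G_p$ to $\Q$ if $p\in T(\sigma)^+$ and to zero otherwise, which identifies this functor.
\qed

\begin{lemma}\label{lemma:lowdegrees}
There is a map of algebras $E\to A$, which is an isomorphism on homology in degrees less than $m:=l-1-d$, and an equivalence $\Perf\cW(X')\simeq\Perf A$.
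The cotangent fibre at a point of $Y_T$, for $T\in\cF$, corresponds to the module induced from $F\mapsto F[T^+]$.
\end{lemma}
\proof of Lemma \ref{lemma:lowdegrees}.
Constructible sheaves on $Y$ are representations of the exit path category (\cite[Appendix A.9]{Lur}, \cite{PT}).
An exit path from $Y_\sigma$ to $Y_{\sigma'}$ is a path in the manifold with corners $\overline Y_{\sigma'}$ which enters the interior immediately.
So the space of exit paths between chosen points is empty unless $\sigma\leq\sigma'$, and in that case it is homotopy equivalent to $\Omega Y_{\sigma'}$.
Let $A_1$ be the algebra of chains on these spaces, so that constructible sheaves are $A_1$-modules.
The exit path category of $K^\circ$ is $\cS$.
So we have a map from the incidence algebra $E_1$ of $\cS$ to $A_1$.
By Lemma \ref{lemma:sphere} it is an isomorphism on homology in degrees less than $l-1$.
Hence $A_1$ is obtained from $E_1$ by attaching cells of degree at least $l-1$ between evaluations.

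Sheaves in $\Sh_\Lambda(Y)$ are constructible.
The microsupport of a constructible sheaf $F$ is the closure of the set of generic conormal covectors with non-zero microstalk (\cite[Chapter 8]{KS}, \cite[Section 4]{GPS2}).
A generic conormal covector along $Y_\sigma$ is $\xi=\sum_{p\in A(\sigma)}\xi_p\,dx_{\chi(p)}$ with all $\xi_p\neq0$.
In a normal slice, cover the half space $\{\xi<0\}$ by its intersections with the half spaces $\{\xi_px_{\chi(p)}<0\}$.
This shows that the microstalk is the total fibre of the cube of stalks obtained by changing zeros $\sigma(p)$ to $-\operatorname{sign}\xi_p$.
The strata are connected, so its vanishing can be tested on $K^\circ$.

We have $F\in\Sh_\Lambda(Y)$ exactly when these total fibres vanish for $|A(\sigma)|\geq2$, and also for $|A(\sigma)|=1$ and $\xi_p>0$.
By induction on $|A(\sigma)|$, this is equivalent to conditions (i) and (ii) for $F|_{K^\circ}$.
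So $\Sh_\Lambda(Y)$ is obtained from $\Mod A_1$ by killing finitely many objects induced from $E_1$.
Killing them over $E_1$ gives $E$, by Lemma \ref{lemma:combinatorial}.

Killing objects commutes with attaching cells.
So by Theorem \ref{thm:sheaves}, $\cW(T^*Y,\Lambda)$ is obtained from $E$ by attaching cells of degree at least $l-1$ between the modules $F\mapsto F[T^+]$.
The linking disc of $\Lambda_p$ is, up to shift, the cone of $F(\dn p\setminus p)\to F(\dn p)$.
This is the simple $E$-module at $p$.
By Theorem \ref{thm:handles}, we get $\cW(X')$ by attaching further cells of degree $n-1$ at these simple modules.

All the modules involved have projective resolutions of length at most $d$.
A cell of degree $j$ between two such resolutions is a matrix of cells of degree at least $j-d$ between projective modules.
So $\cW(X')$ is Morita equivalent to an algebra $A$ obtained from $E$ by adding generators of degree at least $m$.
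As $m\geq2$ and $E$ is concentrated in degree $0$, the lemma follows.
\qed

\subsection{Recognizing the Calabi--Yau completion}

\begin{lemma}\label{lemma:recognition}
Let $E\to A$ be a map of algebras which is an isomorphism on homology in degrees less than $m$.
Suppose that $A$ is smooth, that $A^![n]\cong A$, and that $d<m<n-d$ and $n\leq2m$.
Then $A\simeq\Pi_n(E)$ as an algebra under $E$.
\end{lemma}
\proof of Lemma \ref{lemma:recognition}.
Truncation gives a retraction $A\to H_0(A)=E$.
Its fibre $J$ has homology in degrees at least $m$, and so does $N:=J\otimes_AE$.
We have $E\otimes_AE\cong E\oplus N[1]$ as $E$-bimodules.
This is $E^e\otimes_{A^e}A$, so it is perfect.
Applying $E^e\otimes_{A^e}-$ to $A^![n]\cong A$ gives
\[E^![n]\oplus N^\vee[n-1]\cong E\oplus N[1],\]
where $N^\vee$ is the bimodule dual of $N$.

The algebra $E^e$ is finite dimensional, so we can represent both sides by minimal complexes of projective bimodules.
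These are unique up to isomorphism.
The four summands then lie in degrees $[n-d,n]$, at most $n-1-m$, $[0,d]$, and at least $m+1$ respectively.
By our inequalities, the first and last lie above degree $m$ and the other two lie below it.
Hence $N\cong E^![n-1]=\Theta$.

The fibre of $J\to N$ is $J\otimes_AJ$, which has homology in degrees at least $2m$.
The minimal complex of $\Theta$ lies in degrees at most $n-1<2m$.
So the isomorphism $\Theta\to N$ lifts to a bimodule map $\Theta\to J$.
This induces a map of algebras $\Pi:=T_E(\Theta)\to A$, for which $E\otimes_\Pi E\to E\otimes_AE$ is an isomorphism.

Both $\Pi$ and $A$ are non-negatively graded with $H_0=E$.
So tensoring with $E$ detects isomorphisms between bounded below modules over either of them.
Applying this over $A$ shows that $E\otimes_\Pi A\to E$ is an isomorphism.
Applying it over $\Pi$ then shows that $\Pi\to A$ is a quasi-isomorphism.
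\qed

\subsection{Removing cotangent fibres}

\proof of Theorem \ref{thm:realization}.
We have $m=l-1-d$ and $n=l+3d+1$ with $l\geq5d+3$, so the inequalities of Lemma \ref{lemma:recognition} hold.
By Theorem \ref{thm:cy} and Lemmas \ref{lemma:lowdegrees} and \ref{lemma:recognition}, we get $\Perf\cW(X')\simeq\Perf\Pi_n(E)$.

Choose a point of $Y_T$ for each $T\in\cK\cup\{\emptyset\}$.
Choose a Morse function on $Y$ whose global maxima are these points.
It gives a Weinstein handle decomposition of $T^*Y$ in which the cotangent fibres at these points are the cocores of the last handles \cite[Example 11.12]{CE}.
These fibres are disjoint from $\Lambda$, so we can attach the handles along $\Lambda$ before these last handles.
Let $X_0\subset X'$ be the result of leaving out the last handles.

By Theorem \ref{thm:handles}, $\cW(X_0)$ is obtained from $\Pi_n(E)$ by killing the objects induced from $F[T^+]$ for $T\in\cK\cup\{\emptyset\}$.
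A representation of $P^+$ with $F(o)=0$ is the same as a representation of $P$, and then $F[T^+]=F[T]$.
So killing these objects over $E$ gives $B$.
By Lemma \ref{lemma:localization} we get $\Perf\cW(X_0)\simeq\Perf\Pi_n(B)$.

It remains to correct the topology.
The manifold $X'$ is homotopy equivalent to $Y$ with a disc attached along each $H_p$.
So it is $(n-1)$-connected, and $X_0$ is $(n-2)$-connected.
A basis of $H_n(X')$ is given by $Y$ and, for each $p$, the union of the positive side of $H_p$ with the disc.
In the dual basis of $H^n(X')=\Z^{P^+}$, the fibre over $Y_T$ has class equal to the indicator function of $T^+$.
Identifying $K_0(P)$ with $\Z^P$ by dimension vectors, we see that $H^n(X_0)$ is the quotient of $K_0(P)$ by the classes of $\cK$.
This is zero because the presentation is spanning.
Hence $H_n(X_0)=0$ and $H_{n-1}(X_0)$ is free.

Choose maps $S^{n-1}\to\partial X_0$ representing a basis of $H_{n-1}(X_0)$.
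They are nullhomotopic in $X'$, so the contact distribution is trivial along them.
The bundle $TS^{n-1}\otimes\mathbb C$ is also trivial.
By the $h$-principle they are homotopic to a loose Legendrian link \cite[Chapter 7]{CE}.
Attach handles along this link to get $X$.
By Theorem \ref{thm:handles} this does not change the category.
The resulting Weinstein domain is contractible and has simply connected boundary.
So it is a ball by the $h$-cobordism theorem.
\qed

\section{Prescribing the growth function}\label{section:proofs}

Let $d$ be the integer from Theorem \ref{thm:width}, and let $n_0:=8d+4$.

\proof of Theorem \ref{thm:general}.
Choose $k$ with $S=S_k$.
By Theorems \ref{thm:width} and \ref{thm:realization} there is a Weinstein manifold $X_k$ diffeomorphic to $\R^{2n}$ with $\Perf\cW(X_k)\simeq\Perf\Pi_n(B_k)$.
Let $V'$ be a flexible Weinstein structure on $V$ in the given homotopy class of almost complex structures \cite[Theorem 13.1]{CE}.
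Let $X$ be the end connect sum of $X_k$ and $V'$, which we view as a Stein manifold.
It is diffeomorphic to $V$, with the same almost complex structure up to homotopy.
It is obtained from $X_k$ by attaching subcritical handles and critical handles along a loose link.
So by Theorems \ref{thm:handles} and \ref{thm:cy},
\[SH_*(X)\cong HH_*(\cW(X))\cong HH_*(\Pi_n(B_k)).\]

By Lemma \ref{lemma:upper} and Theorem \ref{thm:algebra}(1), there is a constant $c$ with
\[a_X(\lambda)\leq c\,(1+S(c\lambda))\]
for all large $\lambda$.
By Lemma \ref{lemma:lower} and Theorem \ref{thm:algebra}(2), there is a constant $c'$ with
\[a_X(c'\lambda)\geq S(\lambda)-c'\]
for all large $\lambda$.
Also $a_X(\lambda)\geq1$ for large $\lambda$, because $SH_*(X)\neq0$.
Hence $a_X(\lambda)\asymp1+S(\lambda)$.
\qed

\proof of Theorem \ref{thm:main}.
Choose an integer $r$ with $f(j)\leq2^{rj}$ for all $j\geq1$.
Let $S$ consist, for each $j\geq1$, of the first $f(j)-f(j-1)$ words of length $rj$ in lexicographic order.
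This set is computable, and $S(rj)=f(j)-f(0)$.
So $1+S(\lambda)\asymp f(\lambda)$.
Now apply Theorem \ref{thm:general} to $V=\mathbb C^n$.
\qed

\proof of Corollaries \ref{cor:rates} and \ref{cor:intermediate}.
If $\alpha$ is computable, choose a computable sequence of rational numbers $\alpha_i$ with $|\alpha_i-\alpha|\leq1/i$.
Then $f(j):=\max_{1\leq i\leq j+1}\lceil i^{\alpha_i}\rceil$ is computable and non-decreasing, and $f(j)\asymp j^\alpha$.
For intermediate growth we take $f(j):=2^{\lceil j^\beta\rceil}$.
For the last statement let $j_0:=0$ and $j_{i+1}:=2^{2^{j_i}}$, and put $f(j):=2^{j_i}$ for $j_i\leq j<j_{i+1}$.
This function is exponential at the points $j_i$ and logarithmic at the points $j_i-1$.
In each case we apply Theorem \ref{thm:main}.
\qed

\end{document}
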